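\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\renewcommand{\S}{\mathbb S}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\so}{\operatorname{SO}^\circ}

\begin{document}

\title[Rigidity of circle-preserving maps]{Rigidity of circle-preserving maps on sets of dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

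\begin{abstract}
Let $E\subset \S^2$ be a Borel set of Hausdorff dimension greater than one, and let $f:E\to\S^2$ be a Borel injection taking concyclic quadruples to concyclic quadruples. We prove that $f$ is the restriction of a M\"obius transformation, unless its image lies in a circle. The bound on the dimension is sharp. Kim and Oh reached this conclusion for boundary maps of finitely generated Kleinian groups with disconnected ordinary set. Here no group, continuity or topological hypothesis is needed.

More generally, we prove the fundamental theorem of projective geometry for non-degenerate subsets of $\RP^n$ of dimension greater than one, for every $n\ge 2$. It follows that McMullen's question on simplices of zero volume has a positive answer for Zariski dense convex cocompact groups of critical exponent greater than one, in all dimensions. The proofs rest on a rigidity theorem for measurable webs of hyperplanes.
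\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga<\PSL_2(\mathbb C)$ be a Zariski dense Kleinian group with limit set $\La\subset\S^2$. Let $\rho$ be a discrete faithful representation of $\Ga$ with Zariski dense image, which admits a boundary map, that is, a $\rho$-equivariant continuous injection $f:\La\to \S^2$. To show that $\rho$ is a conjugation amounts to showing that $f$ is a M\"obius transformation. When $\La=\S^2$, this is how the rigidity theorems of Mostow \cite{Mo} and Sullivan \cite{Su2} are proved.

For $\La\ne\S^2$, McMullen asked whether it suffices that $f$ take ideal tetrahedra of zero volume to ideal tetrahedra of zero volume. Equivalently, $f$ should map each slice $C\cap\La$ by a circle $C$ into a circle. Kim and Oh \cite{KO1} showed that it does if $\Ga$ is finitely generated and $\S^2-\La$ is disconnected. Measure-theoretic and higher-dimensional versions appear in \cite{KO2}. Their proofs use the dynamics of the self-joining $(\operatorname{id}\times\rho)(\Ga)$, and so depend on the group throughout.

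There is also a classical theorem which involves no group. Carath\'eodory \cite{Ca} proved that an injection of a plane \emph{domain} which takes circles to circles is M\"obius. Like the fundamental theorem of projective geometry (see the historical account in \cite{AS}), it is proved by constructing points as intersections. On a set of measure zero such constructions usually lead out of the set.

In this paper we show that neither a group nor an open set is required. It is enough that the domain of $f$ have Hausdorff dimension greater than one.

\subsection*{Circular slices of Borel sets}
We write $\dim$ for Hausdorff dimension and $\cH^s$ for Hausdorff measure.

\begin{theorem}\label{main}
Let $E\subset\S^2$ be a Borel set with $\dim E>1$, and let $f:E\to\S^2$ be a Borel injection. Suppose that $f$ takes any four concyclic points of $E$ to four concyclic points. Then either $f(E)$ lies in a circle, or $f$ is the restriction to $E$ of a M\"obius transformation.
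\end{theorem}

M\"obius transformations may reverse orientation. Note that the conclusion holds at every point of $E$.

\begin{rmk}
\begin{enumerate}
\item The theorem fails in dimension one, even for real analytic maps between ellipses (Example \ref{ivory}).
\item By Bishop and Jones \cite{BJ}, the limit set of a finitely generated Kleinian group is totally disconnected, a circle, or of dimension greater than one. Hence Theorem \ref{main} contains the answer to McMullen's question given in \cite{KO1}, and shows that equivariance can be dropped from it.
\item The theorem applies equally to Cantor sets of dimension greater than one, and to every connected polynomial Julia set other than a circle or a segment \cite{Zd}.
\end{enumerate}
\end{rmk}

\subsection*{Joinings}
One can replace the graph of $f$ by a measure on $\S^2\times\S^2$, and all circles by a set of circles of positive measure. Call a compactly supported finite measure $\nu$ on a Euclidean space \emph{thick} if
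$$\iint |x-y|^{-t}\,d\nu(x)\,d\nu(y)<\infty\quad\text{for some } t>1 .$$
If $\mu$ is a measure on $\S^2\times\S^2$ with thick first marginal, then for almost every circle $C$ it has a natural slice $\mu_C$ on $C\times\S^2$ (Section \ref{slices}).

\begin{theorem}\label{join}
Let $\mu$ be a finite Borel measure on $\S^2\times \S^2$ whose first marginal is thick and whose second marginal has no atoms. Suppose that for each circle $C$ in a set of positive measure there is a circle $D$ with $\mu_C(C\times D)>0$. Then $\mu$ gives positive mass to the graph of a M\"obius transformation, or to $\S^2\times D$ for some circle $D$.
\end{theorem}

\subsection*{Simplices of zero volume}
An ideal simplex of $\mathbb H^{d+1}$ has zero volume when its $d+2$ vertices lie on a hypersphere of $\S^d$. The threshold remains one in every dimension, but an exceptional family appears. A \emph{cyclide} is the intersection of $\S^d\subset\RP^{d+1}$ with a quadric not containing $\S^d$.

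\begin{theorem}\label{sphere}
Let $d\ge2$ and $s>1$. Let $E\subset\S^d$ be a Borel set with $\cH^s(E)>0$, and let $f:E\to\S^d$ be a Borel map such that
$$\cH^s(E\cap S)=\cH^s(f^{-1}S)=0\quad\text{for every hypersphere } S.$$
If $f$ takes simplices of zero volume to simplices of zero volume, then $f$ is the restriction of a projective transformation of $\RP^{d+1}$. If $E$ does not lie in a cyclide, then $f$ is the restriction of a M\"obius transformation.
\end{theorem}

Ellipsoids show that the exception is needed when $d\ge3$.

\begin{cor}\label{group}
Let $\Ga<\so(d+1,1)$ be Zariski dense and convex cocompact, with $\dim\La>1$. Let $\rho:\Ga\to\so(d+1,1)$ have Zariski dense image, and let $f:\La\to\S^d$ be continuous and $\rho$-equivariant. If $f$ takes simplices of zero volume to simplices of zero volume, then $\rho$ is the conjugation by a M\"obius transformation extending $f$.

For $d=2$, it suffices that $f(C\cap\La)$ lie in a circle for all $C$ in a non-empty open subset of the space of circles meeting $\La$.
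\end{cor}

The corresponding result in \cite{KO2} assumes the existence of a doubly stable circle. Every circle close to such a circle meets $\La$, which forces $\dim\La\ge d-1$. On the other hand, \cite{KO1} and \cite{KO2} also bound the size of the union of the slices that are mapped into circles. Those statements do not follow from ours.

\subsection*{Hyperplane slices}
Theorems \ref{main} and \ref{sphere} are deduced from the following version of the fundamental theorem of projective geometry.

\begin{theorem}\label{proj}
Let $n\ge2$ and $s>1$. Let $E\subset\RP^n$ be a Borel set with $\cH^s(E)>0$, and let $f:E\to\RP^n$ be a Borel map such that
$$\cH^s(E\cap P)=\cH^s(f^{-1}P)=0\quad\text{for every hyperplane } P.$$
If $f(E\cap P)$ lies in a hyperplane for every hyperplane $P$, then $f$ agrees $\cH^s$-almost everywhere with a projective transformation.
\end{theorem}

It is enough to check the last hypothesis on $(n+1)$-tuples, since a set which lies in no hyperplane contains $n+1$ independent points.

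\subsection*{Curves}
In the critical dimension four points do not suffice, but five do.

\begin{theorem}\label{five}
Let $E\subset \S^2$ be a Borel subset of a countable union of rectifiable curves, and let $f:E\to\S^2$ be a Borel injection. Suppose that each circle in a set of positive measure contains five points of $E$ with concyclic images. Then $E$ has a subset of positive length on which $f$ is M\"obius or takes its values in a circle.
\end{theorem}

\subsection*{On the proofs}
The map $f$ induces a measurable map $\varphi$ on a set of hyperplanes. This set has positive Lebesgue measure because $\dim E>1$. Each point of $E$ is a hyperplane in the dual space, and $\varphi$ sends it into a hyperplane. Thus $\varphi$ resembles an equivalence between two webs of hyperplanes. On an open set, an equivalence of linear webs with $n+2$ foliations is projective: see Prenowitz \cite{Pr} for homeomorphisms in the plane, and Pirio \cite{Pi} for analytic webs in any dimension. In our case there are no foliations and $\varphi$ has no regularity. We proceed as follows.

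\begin{enumerate}
\item We blow up at a typical point and prove a compactness theorem (Proposition \ref{compact}). In the limit, the data carried by two transverse hyperplanes through a point become independent, and this rules out oscillation. The argument is in the spirit of the compensated compactness of Murat and Tartar \cite{Ta}.
\item We apply compactness twice. The first application shows that $\varphi$ is close to an affine map at small scales. The second, made to the distance between $\varphi$ and the projective maps, shows that this distance is zero (Theorem \ref{web}).
\item In higher dimensions we must know that typical slices of $E$ contain enough points in general position. We deduce this from (2), by comparing two linear projections of $E$ (Theorem \ref{gp}).
\end{enumerate}

\subsection*{Question}
Does Theorem \ref{main} hold for compact $E$ when $f$ is not assumed measurable?

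\section{Slices of measures}\label{slices}

Fix $n\ge2$. We write points of $\R^n$ as $y=(y',y_n)$ and put $\xi(y)=(y',1)$. For $p,y\in\R^n$, let
$$P_p=\{y:\xi(y)\cdot p=y_n\},\qquad H_y=\{p:\xi(y)\cdot p=y_n\}.$$
The $P_p$ are the non-vertical hyperplanes. Thus $p$ is an affine coordinate on the dual projective space, and $H_y$ is the set of hyperplanes through $y$. Points of $P_p$ are affinely independent exactly when their vectors $\xi(y)$ are linearly independent. Each projective transformation $g$ of the $p$-space is dual to a projective transformation $G$ of the $y$-space: $g$ carries $H_y$ to $H_z$ if and only if $Gy=z$.

Let $\mu$ be a finite Borel measure on a compact metric space $X$, equipped with a continuous map $x\mapsto y$ to $\R^n$. We write $\xi_x=\xi(y)$, $t_x=y_n$ and $H_x=H_y$. We say that $\mu$ has \emph{absolutely continuous projections} if its image under almost every linear form in $y$ is absolutely continuous. In that case the weak limit
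\begin{equation}\label{def}
\mu_p=\lim_{\e\to0}\mu_p^\e,\qquad \mu_p^\e=\frac1{2\e}\,\mu|_{\{x:\,|\xi_x\cdot p-t_x|\le\e\}},
\end{equation}
exists for almost every $p$. We call it the \emph{slice} of $\mu$ by $P=P_p$ and also denote it by $\mu_P$. A change of affine coordinates multiplies it by a positive number. For almost every $p'$ we have the disintegration $\mu=\int\mu_{(p',p_n)}\,dp_n$. Hence, for Borel $F\ge0$,
\begin{equation}\label{inc}
\iint F(x,p)\,d\mu_p(x)\,dp=\int_X\int_{H_x}F(x,p)\,dp'\,d\mu(x).
\end{equation}
We denote this measure on $X\times\R^n$ by $\lambda$. By \eqref{inc}, a $\mu$-null set is $\mu_p$-null for almost every $p$.

We use the following standard facts; see \cite[Theorems 8.8, 9.3, 9.7, 10.7]{Ma}.

\begin{theorem}\label{mattila}
\begin{enumerate}
\item A Borel set $E$ with $\cH^s(E)>0$ contains the compact support of a measure $\nu\neq 0$ with $\nu(B(y,r))\le r^s$ for all $y$ and $r$. Such a measure vanishes on $\cH^s$-null sets, and it is thick if $s>1$.
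\item If $\nu$ is thick, then almost every projection of $\nu$ to a line has a density in $L^2$, and almost every slice $\nu_P$ has no atoms.
\item If $\nu$ is thick and $2\le k<n$, then the orthogonal projection of $\nu$ to almost every $k$-dimensional subspace is thick.
\end{enumerate}
\end{theorem}

For independent vectors $\xi_1,\dots,\xi_k$, we write $\prod_i\delta(\xi_i\cdot p-t_i)\,dp$ for the limit of the measures $(2\e)^{-k}\prod_i\mathbf 1_{|\xi_i\cdot p-t_i|\le\e}\,dp$. It is a multiple of Lebesgue measure on an affine subspace, and it depends continuously on the $\xi_i$ and $t_i$. For example, $\delta(\xi_x\cdot p-t_x)\,dp$ is the measure $dp'$ on $H_x$.

\begin{lemma}\label{cross}
Let $\mu$ have absolutely continuous projections, and let $k\le n$. On the open subset of $X^k\times\R^n$ where $\xi_{x_1},\dots,\xi_{x_k}$ are independent,
$$d\mu_p(x_1)\cdots d\mu_p(x_k)\,dp\ \le\ \prod_{i}\delta(\xi_{x_i}\cdot p-t_{x_i})\,dp\;d\mu(x_1)\cdots d\mu(x_k).$$
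In particular, a $\mu^{k}$-null set of such tuples is $\mu_p^{k}$-null for almost every $p$.
\end{lemma}

\begin{proof}
Let $F\ge0$ be continuous with compact support in this open set. By \eqref{def} and Fatou's lemma, its integral against the left side is at most $\liminf_{\e\to0}\iint F\,d(\mu_p^\e)^k\,dp$. Integrating first in $p$ and using dominated convergence, we see that this limit is the integral of $F$ against the right side.
\end{proof}

\section{Blow-ups of measurable webs}\label{blow}

From now on $X$ is a compact subset of $\R^n\times\R^n$. For $x=(y,z)\in X$ we keep the notation $\xi_x,t_x,H_x$, and set $\eta_x=\xi(z)$ and $H'_x=H_z$. A tuple of points of $X$ is \emph{generic} if any $n$ of its vectors $\xi_x$ are independent and any $n$ of its vectors $\eta_x$ are independent.

\begin{Def}
A \emph{measurable web} consists of a measure $\mu$ on $X$ with absolutely continuous projections, a Borel set $A\subset\R^n$ of positive measure, and a Borel map $\varphi:A\to\R^n$, with the following property. For every $p\in A$, the measure
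$$m_p=\mu_p|_{\{x:\ \varphi(p)\in H'_x\}}$$
is defined, and $m_p^{\,n+2}$ gives positive mass to the generic tuples.
\end{Def}

In other words, $m_p$ is the part of the slice $\mu_p$ which lies on $P_p\times P_{\varphi(p)}$. Put $m_p=0$ and $\varphi(p)=0$ for $p\notin A$, and let
$$I=\{(x,p): p\in A\cap H_x,\ \varphi(p)\in H'_x\},\qquad I_x=\{p:(x,p)\in I\}.$$
Then $\lambda|_I=dm_p\,dp$. In this section we assume that $m_p(X)$ is bounded in $p$.

Let $B_R$ be the ball of radius $R$ about $0$. We measure the size of a Borel map $w:\R^n\to\R^n$ by the quantile
$$\|w\|=\min\Big\{s\ge0:\ |\{q\in B_1:|w(q)|>s\}|\le \tfrac{1}{2n}|B_1|\Big\}.$$
It is homogeneous, and it tends to zero when $w\to0$ in measure on $B_1$. This section is devoted to the following compactness statement.

\begin{prop}\label{compact}
Almost every $p_0\in A$ has the following property. Let $r_k\to0$, and let $w_k:\R^n\to\R^n$ be Borel maps with $\|w_k\|\le2$. Suppose that there are affine functions $a_{k,x}$ on $\R^{n-1}$, Borel in $x$, such that
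\begin{equation}\label{rel}
\eta_x\cdot w_k(q)=a_{k,x}(q')\quad\text{whenever }(x,p_0+r_kq)\in I .
\end{equation}
Then a subsequence of $w_k$ converges locally in measure to a locally bounded map $w$. For $m_{p_0}$-almost every $x$, the function $\eta_x\cdot w$ agrees almost everywhere with a function which is affine on each hyperplane $\{\xi_x\cdot q=t\}$. If all $a_{k,x}$ are constant, then ``affine'' can be replaced by ``constant''.
\end{prop}

\subsection*{Choice of the base point}
Near a typical point, $I$ is almost a union of whole hyperplanes.

\begin{lemma}\label{base}
For almost every $p_0\in A$ there are Borel sets $X_r\subset X$ such that, for all $R>0$ and $u\in C(X)$, as $r\to0$,
\begin{gather}
\int_{B_R}\Big|\int_{X_r}u\,dm_{p_0+rq}-\int_X u\,dm_{p_0}\Big|\,dq\to0,\label{a}\\
\lambda\big((X_r\times B(p_0,Rr))-I\big)=o(r^n).\label{b}
\end{gather}
\end{lemma}

\begin{proof}
For $(x,p)\in I$, let $d(x,p,s)$ be the supremum over $s'\le s$ of the proportion of $H_x\cap B(p,s')$ lying outside $I_x$. By the density theorem in $H_x$, it decreases to $0$ as $s\to0$, for $\lambda$-almost every $(x,p)\in I$. So for each rational $\e>0$, the functions
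$$b_{\e,s}(p)=m_p\{x:d(x,p,s)>\e\}$$
tend to $0$ almost everywhere as $s\to0$. Let $p_0$ be a point where this holds for all such $\e$. We also require $p_0$ to be a Lebesgue point of every $b_{\e,s}$ with $s$ rational, and of $p\mapsto\int u\,dm_p$ for $u$ in a countable dense subset of $C(X)$.

For an integer $j\ge2$, let $X_{r,j}$ be the set of $x$ such that $H_x$ meets $B(p_0,jr)$ and a proportion at most $j^{-n-1}$ of $H_x\cap B(p_0,2jr)$ lies outside $I_x$. Since $m_p(X)$ is bounded,
$$\lambda\big((X_{r,j}\times B(p_0,2jr))-I\big)\le 2j^{-n-1}\int_{B(p_0,2jr)}m_p(X)\,dp=O(r^n/j).$$
If $(x,p)\in I$, $p\in B(p_0,jr)$ and $x\notin X_{r,j}$, then $d(x,p,3jr)>\e$ for a rational $\e>0$ depending only on $j$ and $n$. Hence for every rational $s>0$,
$$\limsup_{r\to0}\int_{B_j}m_{p_0+rq}(X-X_{r,j})\,dq\le|B_j|\,b_{\e,s}(p_0),$$
and so the left side is zero. It remains to take $X_r=X_{r,j(r)}$, where $j(r)\to\infty$ slowly enough.
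\end{proof}

\subsection*{Proof of Proposition \ref{compact}}
Let $p_0$ be as in Lemma \ref{base} and put $m=m_{p_0}$. After scaling $\mu$, we may assume that $m(X)=1$. Let $\cA$ be the space of affine functions on $\R^{n-1}$, with a norm $|\cdot|$. Let $\overline\cA$ and $\overline{\R^n}$ be the one-point compactifications. We pass to subsequences freely.

\medskip
\noindent{\bf Step 1: The limit measures.}
The point $p_0+r_kq$ lies on $H_x$ when $\xi_x\cdot q=t_{k,x}$, where $t_{k,x}=(t_x-\xi_x\cdot p_0)/r_k$. Let $\nu_k$ be the image of $r_k^{-1}\mu|_{X_{r_k}}$ under $x\mapsto(x,t_{k,x},a_{k,x})$. Let $m_{k,q}$ be the image of $m_{p_0+r_kq}|_{X_{r_k}}$ under $x\mapsto(x,a_{k,x})$. By \eqref{inc}, as measures in $(q,x,a)$,
\begin{equation}\label{one}
dm_{k,q}(x,a)\,dq\le\delta(\xi_x\cdot q-t)\,dq\,d\nu_k(x,t,a).
\end{equation}
By \eqref{b}, the mass of the difference over any bounded set of $q$ tends to zero. Therefore the $\nu_k$ are locally bounded, and they converge vaguely to a measure $\nu$ on $X\times\R\times\overline\cA$. Testing against functions $u(x)\chi(q')\psi(\xi_x\cdot q)$ and using \eqref{a}, we find that the $(x,t)$-marginal of $\nu$ is $dm\,dt$. Write
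$$d\nu=d\nu_{x,t}(a)\,dm(x)\,dt$$
with probability measures $\nu_{x,t}$. Both sides of \eqref{one} then converge to $d\nu_{x,\xi_x\cdot q}(a)\,dm(x)\,dq$.

Now let $\Pi$ be the vague limit of the measures
$$\Pi_k=\int \delta_q\otimes\delta_{w_k(q)}\otimes m_{k,q}^{\,n+1}\,dq\quad\text{on }\ \R^n\times\overline{\R^n}\times(X\times\overline\cA)^{n+1}.$$
We denote the coordinates by $(q,w,x_1,a_1,\dots,x_{n+1},a_{n+1})$, and write $\xi_i,\eta_i$ for $\xi_{x_i},\eta_{x_i}$. The $(q,w)$-marginal of $\Pi$ has the form $d\kappa_q(w)\,dq$, where $\kappa_q$ is the Young measure of the sequence $w_k$. By \eqref{a}, under $\Pi$ each $x_l$ has law $m$ and is independent of the collection consisting of $q$, $w$ and the $(x_i,a_i)$ with $i\ne l$.

Let $i\ne j$. Rescale Lemma \ref{cross} for pairs and pass to the limit. On the set $\{\xi_i\ne\xi_j\}$, we find that the $(q,x_i,a_i,x_j,a_j)$-marginal of $\Pi$ is at most
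\begin{equation}\label{two}
d\nu_{x_i,\xi_i\cdot q}(a_i)\,d\nu_{x_j,\xi_j\cdot q}(a_j)\,dm(x_i)\,dm(x_j)\,dq .
\end{equation}
The two measures have the same $(q,x_i,x_j)$-marginal, so they are equal on this set.

The following statements hold $\Pi$-almost everywhere.
\begin{enumerate}
\item[(i)] If $w$ and $a_i$ are finite, then $\eta_i\cdot w=a_i(q')$.
\item[(ii)] If $a_j$ is finite for $n$ indices $j$ with independent $\eta_j$, then $w$ is finite.
\item[(iii)] If $w$ is finite, then every $a_i$ is finite.
\end{enumerate}
Indeed, by \eqref{rel}, a point at which (i) or (ii) fails has a neighborhood which is null for every $\Pi_k$. For (iii), fix $K$. An affine function of norm greater than $L$ can be $O(K)$ only on a subset of $\{|q'|<K\}$ of measure $O_K(1/L)$. By \eqref{rel} and \eqref{one}, the open set $\{|q|<K,\ |w|<K,\ |a_i|>L\}$ thus has $\Pi_k$-measure $O_K(1/L)$, uniformly in $k$. Letting $k\to\infty$ and then $L\to\infty$ gives (iii).

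Disintegrate $\Pi$ over $(x_1,\dots,x_{n+1})$. Generic tuples have positive measure, so we may fix a generic tuple outside any given null set. For almost every $q$ we then obtain random variables $w,a_1,\dots,a_{n+1}$ satisfying (i)--(iii). The law of $w$ is $\kappa_q$, the law of $a_i$ is $\nu_{x_i,\xi_i\cdot q}$, and by \eqref{two} the $a_i$ are \emph{pairwise independent}.

\medskip
\noindent{\bf Step 2: No mass escapes to infinity.}
Choose non-zero numbers $s_i$ with $\sum s_i\xi_i=0$, and put $\tau_i=s_i\xi_i\cdot q$. Any $n$ of the $\tau_i$ are coordinates on $\R^n$, and $\sum\tau_i=0$. The probability that $a_i=\infty$ is a function $\alpha_i(\tau_i)$. By (ii), (iii) and pairwise independence, for almost every $q$,
\begin{equation}\label{alpha}
\alpha_i(\tau_i)\le\kappa_q(\infty)\le\sum_{j\ne i}\alpha_j(\tau_j),\qquad
\alpha_i(\tau_i)\le\alpha_i(\tau_i)\sum_{j\ne i}\alpha_j(\tau_j).
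\end{equation}
Since $\|w_k\|\le2$, the mean of $\kappa_q(\infty)$ over $B_1$ is at most $1/(2n)$. So $\kappa_q(\infty)<1/n$ on a set of positive measure. On that set $\sum_{j\ne i}\alpha_j(\tau_j)<1$, and \eqref{alpha} forces $\alpha_i(\tau_i)=0$ for all $i$. Hence the set $Z_i\subset\R$ of density points of $\{\alpha_i=0\}$ has positive measure.

By \eqref{alpha}, the implication
\begin{equation}\label{imp}
\tau_j\in Z_j\ \text{ for all }j\ne i\quad\Longrightarrow\quad \tau_i\in Z_i
\end{equation}
holds for almost every $q$. We claim that it holds for every $q$. Suppose that $\tau_j\in Z_j$ for $j\ne i$. The convolution of the $n$ indicator functions of the sets $Z_j\cap[\tau_j-1,\tau_j+1]$ is continuous, as $n\ge 2$. It is positive at $-\tau_i$, because the $\tau_j$ are density points. By Fubini's theorem, almost every number close to $\tau_i$ then belongs to $Z_i$, and hence so does $\tau_i$.

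Take $\tau_1,\tilde\tau_1\in Z_1$ and $\tau_j\in Z_j$ for $j\ge3$, and define $\tau_2$ by $\sum\tau_j=0$. By \eqref{imp}, $\tau_2\in Z_2$. Replacing $\tau_1$ by $\tilde\tau_1$ and applying \eqref{imp} with $i=3$, we get $\tau_3+\tau_1-\tilde\tau_1\in Z_3$. Thus $Z_3$ is invariant under translation by all differences of elements of $Z_1$. By Steinhaus' theorem these differences fill a neighborhood of $0$, so $Z_3=\R$. By symmetry $Z_i=\R$ for all $i$, and $\kappa_q(\infty)=0$ almost everywhere.

\medskip
\noindent{\bf Step 3: There is no oscillation.}
Choose non-zero numbers $c_i$ with $\sum c_i\eta_i=0$, and fix a typical $q$. The random variables $h_i=c_i\eta_i\cdot w=c_ia_i(q')$ are finite and pairwise independent, and their sum is zero. Choose $K$ with $\mathbb P(|h_j|>K)<1/n$ for all $j$. Then
$$\mathbb P(|h_i|>nK)\le\mathbb P(|h_i|>nK)\sum_{j\ne i}\mathbb P(|h_j|>K),$$
so $|h_i|\le nK$ almost surely. The variances therefore exist, and
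$$\sum\operatorname{Var}h_i=\operatorname{Var}\sum h_i=0.$$
Hence $\kappa_q$ is a point mass, at a point which we call $w(q)$. This means that $w_k\to w$ locally in measure.

By (i), (iii) and Fubini's theorem, for $m$-almost every $x$ and almost every $t$, the measure $\nu_{x,t}$ is a point mass at some $a_{x,t}\in\cA$, and
$$\eta_x\cdot w(q)=a_{x,\xi_x\cdot q}(q')\quad\text{for almost every }q.$$
If the $a_{k,x}$ are constant, so are the $a_{x,t}$.

\medskip
\noindent{\bf Step 4: The limit is locally bounded.}
We may assume that the last identity holds for $x_1,\dots,x_{n+1}$. Fix $R$. Given $\e>0$, choose $K$ so that for each $j$ we have $|a_{x_j,t}|\le K$ for all $t\in\xi_j\cdot B_{2R}$ outside a set of measure $\e$. Let $H=\{\xi_i\cdot q=t\}$ meet $B_R$. The forms $\xi_j$ with $j\ne i$ are non-constant on $H$. So if $\e$ is small, independently of $t$, then on half of the disc $H\cap B_{2R}$ we have $|a_{x_j,\xi_j\cdot q}|\le K$ for all $j\ne i$. For almost every $t$, the identity $\sum_j c_ja_{x_j,\xi_j\cdot q}(q')=0$ holds almost everywhere on $H$. The affine function $a_{x_i,t}$ is then $O_R(K)$ on half of the disc, and hence on all of it. So each $\eta_i\cdot w$ is essentially bounded on $B_R$, and so is $w$. \qed

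\section{Rigidity of measurable webs}

We now prove the theorem on which the rest of the paper depends.

\begin{theorem}\label{web}
Let $(\mu,A,\varphi)$ be a measurable web. There is a set $A_0\subset A$ of positive measure for which one of the following holds.
\begin{enumerate}
\item The map $\varphi$ equals a constant $c$ on $A_0$, and $\mu\{(y,z):z\in P_c\}>0$.
\item The map $\varphi$ agrees on $A_0$ with a projective transformation $g$. For almost every $p\in A_0$ and $m_p$-almost every $(y,z)$ we have $z=Gy$, where $G$ is dual to $g$. In particular, $\mu$ gives positive mass to the graph of $G$.
\end{enumerate}
\end{theorem}

\subsection*{The linearized equations}
The second part of the next lemma is an infinitesimal form of the uniqueness of the projective connection of an $(n+2)$-web (cf.\ \cite{Pi}). We say that vectors in $\R^n$ are in general position if any $n$ of them are independent.

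\begin{lemma}\label{lin}
Let $w:\R^n\to\R^n$ be measurable and locally bounded. All identities below are meant almost everywhere.
\begin{enumerate}
\item Let $\xi_1,\dots,\xi_{n+1}$ and $\eta_1,\dots,\eta_{n+1}$ be two families in general position. If each $\eta_i\cdot w$ is a function of $\xi_i\cdot q$, then $w(q)=Mq+c$, where the matrix $M$ is zero or invertible.
\item Let $\xi_1,\dots,\xi_{n+2}$ be in general position. If each $\xi_i\cdot w$ is affine on the hyperplanes $\{\xi_i\cdot q=t\}$, then $w(q)=L(q)-D(q)q$, where $L:\R^n\to\R^n$ is affine and $D:\R^n\to\R$ is linear.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypotheses are preserved by convolution. The affine maps, and the maps in the conclusion of (2), form finite-dimensional spaces. So we may assume that $w$ is smooth when proving that it belongs to these spaces.

(1) Write $\eta_i\cdot w=h_i(\xi_i\cdot q)$ and $\sum c_i\eta_i=0$ with all $c_i\ne0$. Taking Hessians gives $\sum c_ih_i''\,\xi_i\otimes\xi_i=0$. The $n+1$ tensors $\xi_i\otimes\xi_i$ are independent, so $h_i''=0$ and $w=Mq+c$. We have $M^{T}\eta_i=\beta_i\xi_i$ for some numbers $\beta_i$, and $\sum c_i\beta_i\xi_i=0$. Hence either all $\beta_i$ vanish or none does.

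(2) After a linear change of coordinates and a scaling of the $\xi_i$, we may assume that $\xi_i=e_i$ for $i\le n$, $\xi_{n+1}=(1,\dots,1)$ and $\xi_{n+2}=(c_1,\dots,c_n)$, with distinct non-zero $c_i$. Fix $q$, and let $Q(v)$ be the second derivative of $w$ at $q$ in the direction $v$. The quadratic form $\xi_i\cdot Q(v)$ is divisible by $\xi_i\cdot v$. Thus $Q_i=v_i\ell_i(v)$ for $i\le n$, and $\sum v_i\ell_i=(\sum v_i)\ell$, with linear forms $\ell_i$ and $\ell$. It follows that $\ell_i-\ell=\sum_jb_{ij}v_j$ with $b$ antisymmetric. The form
$$\sum_ic_iv_i(\ell_i-\ell)=\sum_{i<j}(c_i-c_j)b_{ij}v_iv_j$$
is divisible by $\sum c_iv_i$ and contains no squares, so it vanishes. Hence $b=0$ and $Q(v)=\ell(v)v$.

We have shown that $\partial_j\partial_kw_i=\delta_{ij}u_k+\delta_{ik}u_j$ for smooth functions $u_j$. For $j\ne k$, computing $\partial_j\partial_k^2w_j$ in two ways gives $\partial_ku_k=0$. Computing $\partial_j\partial_k^2w_k$ in two ways gives $2\partial_ju_k=\partial_ku_j$, and by symmetry both sides vanish. So the vector $u=(u_j)$ is constant, and $w(q)-(u\cdot q)q$ is affine.
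\end{proof}

\subsection*{Proof of Theorem \ref{web}}
After shrinking $A$, we may assume that $m_p(X)$ is bounded. Suppose that $\varphi$ agrees with no constant and no projective transformation on a subset of $A$ of positive measure. Choose a density point $p_0$ of $A$ as in Proposition \ref{compact}, and set $m=m_{p_0}$. Take $r_k\to0$ and put $\varphi_k(q)=\varphi(p_0+r_kq)$. Call a subset of $B_1$ \emph{large} if its measure is at least $(1-\frac1{2n})|B_1|$. For all large $k$,
\begin{equation}\label{not}
\text{$\varphi_k$ is neither constant nor projective on any large set.}
\end{equation}
We will use the following remark: if $v_j\to v$ pointwise and $\|v_j\|\to0$, then $v$ vanishes on a large set.

\medskip
\noindent{\bf Step 1: Distance to the constants.}
Let $\e_k=\inf_c\|\varphi_k-c\|$. Any two large sets meet, so minimizing sequences are bounded. By the remark and \eqref{not}, $\e_k>0$. Choose $c_k$ with $\|\varphi_k-c_k\|\le2\e_k$, and put $w_k=(\varphi_k-c_k)/\e_k$. By the definition of $I$, \eqref{rel} holds with constant functions $a_{k,x}$. By Proposition \ref{compact} and Lemma \ref{lin}(1), a subsequence of $w_k$ converges locally in measure to a map $Mq+c$. Since $\|w_k-c\|\ge1$, the matrix $M$ is non-zero, and hence invertible. Moreover, $M^T\eta_x$ is a non-zero multiple of $\xi_x$ for $m$-almost every $x$.

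Set $\psi_k=w_k-c$. Then $\psi_k\to M$ locally in measure. For each $x$, the function $\eta_x\cdot\psi_k$ is constant on $\{q:(x,p_0+r_kq)\in I\}$.

\medskip
\noindent{\bf Step 2: Distance to the projective maps.}
Let
$$\e_k'=\inf_{D,L}\|(1+D)\psi_k-L\|,$$
where $D:\R^n\to\R$ is linear and $L:\R^n\to\R^n$ is affine. We claim that $\e_k'>0$ for large $k$.

Suppose that $\e_k'=0$. Take a minimizing sequence of pairs $(1+D,L)$, and divide each pair by the Euclidean norm of its coefficients, which is at least $1$. By the remark, we obtain a non-zero pair $(\tilde D,\tilde L)$ of affine maps with $\tilde D\psi_k=\tilde L$ on a large set. Necessarily $\tilde D\ne0$. By \eqref{not}, the $(n+1)\times(n+1)$ matrix of $(\tilde L,\tilde D)$ is singular. Hence $\psi_k$ sends a large set into a hyperplane. This is impossible for large $k$, because $\psi_k\to M$ in measure. The claim follows.

Choose $D_k$ and $L_k$ so that
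$$v_k=\big((1+D_k)\psi_k-L_k\big)/\e_k'$$
satisfies $\|v_k\|\le2$. By the last sentence of Step 1, $v_k$ satisfies \eqref{rel} with affine functions $a_{k,x}$. By Proposition \ref{compact}, a subsequence converges to a locally bounded map $v$. For $m$-almost every $x$, the function $\xi_x\cdot M^{-1}v$ is a multiple of $\eta_x\cdot v$, so it is affine on the hyperplanes $\{\xi_x\cdot q=t\}$. Apply Lemma \ref{lin}(2) to $M^{-1}v$ and a generic $(n+2)$-tuple. We get
$$v(q)=L(q)-D(q)Mq$$
with $L$ affine and $D$ linear. Therefore $v_k+D\psi_k-L\to0$ in measure on $B_1$. But
$$\e_k'(v_k+D\psi_k-L)=(1+D_k+\e_k'D)\psi_k-(L_k+\e_k'L),$$
so $\|v_k+D\psi_k-L\|\ge1$ by the definition of $\e_k'$. This contradiction shows that $\varphi$ is constant or projective on a set $A_0\subset A$ of positive measure.

\medskip
\noindent{\bf Step 3: Duality.}
The set $I_0=I\cap(X\times A_0)$ has positive $\lambda$-measure. If $\varphi=c$ on $A_0$, then $z\in P_c$ on $I_0$, and (1) follows from \eqref{inc}. Suppose that $\varphi=g$ on $A_0$. For $\lambda$-almost every $(x,p)\in I_0$, the set $I_x\cap A_0$ has positive measure in $H_x$, and so spans $H_x$. Since $g$ maps this set into $H'_x$, it carries $H_x$ to $H'_x$. This means that $z=Gy$. \qed

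\section{General position of slices}

To apply Theorem \ref{web}, we need generic tuples on slices. For circles this is easy, since three distinct points of a circle are never collinear. In general we use the following analogue of the general position theorem for algebraic curves. A measure \emph{charges} a set if it gives it positive mass.

\begin{theorem}\label{gp}
Let $\nu$ be a thick measure on $\R^n$ which charges no hyperplane. For almost every hyperplane $P$, the slice $\nu_P$ charges no proper affine subspace of $P$.
\end{theorem}

Related non-concentration statements arise in work on radial projections \cite{OSW,Ren}, where the methods are quite different.

\begin{lemma}\label{graph}
Let $k\ge2$. Let $\mu$ be a compactly supported finite measure on $\R^k\times\R$, with coordinates $(y,u)$, which charges no hyperplane and has thick $y$-marginal. Then the following holds for almost every hyperplane $P\subset\R^k$ and every affine function $\alpha$ on $P$. The measure $(\mu_P|_{\{u=\alpha(y)\}})^{k+2}$ does not charge the set of tuples in which any $k$ of the points $y$ are affinely independent.
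\end{lemma}

\begin{proof}
Suppose not. The set of pairs $(P,\alpha)$ which violate the conclusion is Borel. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, there is a Borel choice of such pairs $(P_p,\alpha_p)$, for $p$ in a Borel set $A$ of positive measure. Write $\alpha_p(y)=\xi(y)\cdot\varphi(p)$ and put $z=(y',u)$. Then $\eta_x=\xi_x$, and $u=\alpha_p(y)$ means that $\varphi(p)\in H_z$. So we have a measurable web in dimension $k$.

Apply Theorem \ref{web}. In case (1), $\mu$ charges the hyperplane $u=\xi(y)\cdot c$, contrary to assumption. In case (2), for almost every $p\in A_0$ there are $k+1$ hyperplanes through $p$, with normals in general position, each of which is carried by $g$ to a parallel hyperplane. So the derivative of $g$ at $p$ is a scalar. By analyticity, $\partial_ig_j=\beta\delta_{ij}$ everywhere, for some function $\beta$. As $k\ge2$, this function is constant, and $g(p)=\beta p+c$. Then $\mu$ charges the hyperplane $u=\beta y_k+\xi(y)\cdot c$, again a contradiction.
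\end{proof}

\subsection*{Proof of Theorem \ref{gp}}
Suppose that the theorem fails. Let $j\le n-2$ be the least integer such that, for $P$ in a set of positive measure, $\nu_P$ charges an affine subspace $F\subset P$ of dimension $j$. By Theorem \ref{mattila}(2), $j\ge1$. Put $k=j+1$, so that $2\le k<n$.

Consider pairs $(V,P)$, where $V$ is a $k$-dimensional linear subspace containing the normal vector of $P$. Let $\pi$ be the orthogonal projection to $V$. Then $P=\pi^{-1}Q$ for a hyperplane $Q$ of $V$. Given $P$ and $F$, the map $\pi:F\to Q$ is a bijection for almost every such $V$. By Fubini's theorem and Theorem \ref{mattila}(3), we can fix $V$ with two properties. First, $\pi_*\nu$ is thick. Second, for $Q$ in a set of positive measure, $\nu_{\pi^{-1}Q}$ charges a subspace $F$ which projects bijectively to $Q$, and charges no subspace of smaller dimension.

Let $u$ be a non-zero linear form vanishing on $V$. The measure $\mu=(\pi,u)_*\nu$ charges no hyperplane. By \eqref{def}, $\mu_Q$ is proportional to the image of $\nu_{\pi^{-1}Q}$. On $F$ we have $u=\alpha\circ\pi$ for an affine function $\alpha$. For the measure $\nu_{\pi^{-1}Q}|_F$, almost every $k$-tuple is affinely independent. This contradicts Lemma \ref{graph}. \qed

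\section{Proofs of the main theorems}

\subsection*{Proof of Theorem \ref{proj}}
Fix affine charts in the source and the target. By Theorem \ref{mattila}(1) and the hypotheses, there is a thick measure $\nu\ne0$ on a compact set $K\subset E\cap\R^n$ such that $f(K)$ is a bounded subset of $\R^n$, and neither $\nu$ nor $f_*\nu$ charges a hyperplane. Let $\mu=(\operatorname{id},f)_*\nu$. Almost every slice $\mu_p$ is carried by the graph of $f$.

For almost every $p$, the points $y$ of $\mu_p^{\,n}$-almost every $n$-tuple are affinely independent, by Theorem \ref{gp}. The tuples with affinely dependent images form a $\mu^n$-null set. So by Lemma \ref{cross} the images $z$ are almost surely independent as well. Hence, for almost every $p$ with $\mu_p\ne0$, the set $f(E\cap P_p)$ lies in a unique hyperplane. This hyperplane is the span of the support of the second marginal of $\mu_p$, so it depends measurably on $p$. After a rotation of the target, it is of the form $P_{\varphi(p)}$ for $p$ in a set of positive measure. We have obtained a measurable web. Case (1) of Theorem \ref{web} is excluded by hypothesis. So $f$ agrees with a projective transformation $G_1$ on a compact set $Z_1$ which carries a non-zero thick measure $\nu_1$ charging no hyperplane.

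Suppose that $\cH^s\{f\ne G_1\}>0$. The same argument, applied to this set, produces $Z_2$, $\nu_2$ and $G_2\ne G_1$. Let $\sigma_{i,\theta}\in L^2(\R)$ be the density of the projection of $\nu_i$ in the direction $\theta$. By Plancherel's theorem and the Fourier formula for energies \cite[Lemma 12.12]{Ma},
$$\int_{\S^{n-1}}\int_\R\sigma_{1,\theta}\,\sigma_{2,\theta}\,dt\,d\theta=c_n\iint|x-y|^{-1}\,d\nu_1(x)\,d\nu_2(y)>0 .$$
So both measures have a non-zero slice for all $P$ in a set of positive measure. By Theorem \ref{gp}, almost every such $P$ is spanned by $P\cap Z_1$ and also by $P\cap Z_2$. As $f(E\cap P)$ lies in a hyperplane, $G_1P=G_2P$. Hence $G_1=G_2$, a contradiction. \qed

\subsection*{Proof of Theorem \ref{sphere}}
Regard $E$ as a subset of $\RP^{d+1}$. By Theorem \ref{proj}, $f$ agrees $\cH^s$-almost everywhere with a projective transformation $G$. Let $x$ be any point of $E$. By Theorem \ref{mattila}(1), there is a compact set $Z\subset\{f=G\}$, not containing $x$, which carries a non-zero thick measure $\nu$ charging no hypersphere.

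Identify $\S^d-\{x\}$ with $\R^d$ by stereographic projection from $x$. A hyperplane $P\subset\R^d$ corresponds to a hyperplane $\hat P\subset\RP^{d+1}$ through $x$. Apply Theorem \ref{gp} to $\nu$ in $\R^d$, and then Lemma \ref{graph} with $u=|y|^2$. For almost every $P$, the slice $\nu_P$ charges no proper affine subspace of $P$, and no set $\{y\in P:|y|^2=\alpha(y)\}$ with $\alpha$ affine. If also $\nu_P\ne0$, this says that $Z\cap P$ spans $\hat P$. Since $f(E\cap\hat P)$ lies in a hyperplane, we get $f(x)\in G\hat P$. These $P$ form a set of positive measure, so the only common point of the hyperplanes $\hat P$ is $x$. Hence $f(x)=Gx$.

In particular, $E$ lies in $\S^d\cap G^{-1}\S^d$. Either this set is a cyclide, or $G$ preserves $\S^d$. In the second case, $G$ acts on $\S^d$ as a M\"obius transformation. \qed

\subsection*{Proof of Theorem \ref{main}}
Choose $s$ with $1<s<\dim E$. Circles and cyclides in $\S^2$ have dimension at most one. So if $\cH^s(f^{-1}D)=0$ for every circle $D$, then $f$ is M\"obius by Theorem \ref{sphere}.

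Otherwise, let $Z=f^{-1}D$ satisfy $\cH^s(Z)>0$, and let $x\in E$. Project stereographically from $x$. By Theorem \ref{mattila}(1) and (2), some line meets $Z$ in infinitely many points. Thus some circle through $x$ contains three other points of $Z$. Their images are three distinct points of $D$, so $f(x)\in D$. Hence $f(E)\subset D$. \qed

\subsection*{Proof of Theorem \ref{join}}
We take $n=3$ and regard circles as plane sections of $\S^2\subset\R^3$. For almost every $C$ and $\mu_C^2$-almost every pair, the points $y$ are distinct, by Theorem \ref{mattila}(2). The points $z$ are then distinct as well, by Lemma \ref{cross}, since the second marginal has no atoms. Select $D$ measurably in terms of $C$, as in Lemma \ref{graph}. Rotate the target so that the plane of $D$ is non-vertical for a set of $C$ of positive measure. Almost every $5$-tuple in $C\times D$ is generic, so Theorem \ref{web} applies. In case (1), $\mu$ charges some $\S^2\times D$. In case (2), the first marginal charges $\S^2\cap G^{-1}\S^2$. A thick measure charges no set of dimension at most one, so $G$ preserves $\S^2$. \qed

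\subsection*{Proof of Theorem \ref{five}}
Let $\nu$ be a finite measure equivalent to $\cH^1|_E$, and let $\mu=(\operatorname{id},f)_*\nu$. Almost every linear form on $\R^3$ is non-zero on the tangent line of $E$ at $\nu$-almost every point. By the area formula, $\mu$ has absolutely continuous projections, and for almost every plane $P$ the slice $\mu_P$ has an atom over each point of $E\cap P$. As in the previous proof, we obtain a measurable web.

In case (1) of Theorem \ref{web}, $f$ sends a set of positive length into a circle. In case (2), $f=G$ on a set of positive length. Moreover, each circle in a set of positive measure meets the quadric $G^{-1}\S^2$ in five points, and so lies on it. Hence this quadric is $\S^2$, and $G$ is M\"obius. \qed

\subsection*{Proof of Corollary \ref{group}}
Let $s=\dim\La$ and $\nu=\cH^s|_\La$. By Sullivan \cite{Su1}, $\nu$ is a finite Ahlfors regular measure with support $\La$. We use the following standard property:
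\begin{equation}\label{exp}
\text{if $\nu(Z)>0$, then $\nu(\La-\gamma_kZ)\to0$ for some sequence $\gamma_k\in\Ga$.}
\end{equation}
Indeed, a density point of $Z$ is a conical limit point. So elements of $\Ga$ expand arbitrarily small balls around it, with bounded distortion, to sets which cover all of $\S^d$ except a ball of any prescribed radius.

Suppose that $\nu(f^{-1}S)>0$ for a hypersphere $S$, and apply \eqref{exp} to $Z=f^{-1}S$. A subsequence of $\rho(\gamma_k)S$ converges to a hypersphere or a point. Since $f$ is continuous, this limit contains $f(\La)$. But $f(\La)$ is $\rho(\Ga)$-invariant, and hence Zariski dense in $\S^d$. So $\nu(f^{-1}S)=0$ for all $S$. The same argument for the identity map gives $\nu(S)=0$. Being Zariski dense, $\La$ lies in no cyclide. By Theorem \ref{sphere}, $f=g|_\La$ for a M\"obius transformation $g$. Then $\rho(\gamma)g=g\gamma$ on $\La$, and hence everywhere.

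Finally, let $d=2$, and assume the hypothesis only for an open set $U$ of circles meeting $\La$. Put $\mu=(\operatorname{id},f)_*\nu$. Since $\nu$ has support $\La$, \eqref{inc} shows that $\mu_C\ne0$ for $C$ in a subset of $U$ of positive measure. By Theorem \ref{join} and the previous paragraph, $f$ is M\"obius on a set $Z$ with $\nu(Z)>0$. By equivariance, $f$ is M\"obius on each of the sets $\gamma_kZ$ in \eqref{exp}. For large $k$, any two of these sets meet in positive measure, so the M\"obius transformations coincide. By continuity, $f$ is M\"obius on $\La$. \qed

\subsection*{Sharpness}

\begin{ex}\label{ivory}
Let $E=\{y\in\R^d:\sum y_i^2/b_i=1\}$, where all $b_i>0$ and $b_1\ne b_2$. For $\kappa>0$, consider Ivory's map to a confocal ellipsoid,
$$f(y)=\big(\sqrt{1+\kappa/b_i}\;y_i\big)_{1\le i\le d}.$$
On $E$ we have $|f(y)|^2=|y|^2+\kappa$. So the functions $1,f_i,|f|^2$ span the same space on $E$ as $1,y_i,|y|^2$, and $f$ maps every slice of $E$ by a hypersphere into a hypersphere. The four points $\pm\sqrt{b_1}e_1$, $\pm\sqrt{b_2}e_2$ have absolute cross ratio $4\sqrt{b_1b_2}/(b_1+b_2)$. This number changes when $\kappa$ is added to $b_1$ and $b_2$, so $f$ is not M\"obius.

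For $d\ge3$, this shows that cyclides must be excluded in Theorem \ref{sphere}. For $d=2$, it shows that Theorem \ref{main} fails in dimension one. Since $f$ is analytic, it also shows that five cannot be replaced by four in Theorem \ref{five}.
\end{ex}

\begin{ex}
By Rolle's theorem, the arc $\{(t,t^2,\dots,t^d):1\le t\le2\}$ meets each hyperplane of $\R^d$ in at most $d$ points, and each hypersphere in at most $d+1$ points. So every homeomorphism of the arc maps hyperplane slices into hyperplanes and spherical slices into hyperspheres. One which is the identity on a subarc, but not on the whole arc, is not projective. Thus Theorems \ref{sphere} and \ref{proj} fail for $s=1$ in every dimension.
\end{ex}

\end{document}
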